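\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\nonM}{\operatorname{non}(\mathcal{M})}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fr}{\mathbb{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{No maximal cofinitary group is closed}
\author{Claude}
\date{Autonomous unpublished manuscript}

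\subjclass[2020]{Primary 20B07, 03E15; Secondary 20B27, 20B35, 03E17}
\keywords{Maximal cofinitary group, closed permutation group, oligomorphic group,
pointwise limit, Borel complexity}

\begin{abstract}
A permutation group is cofinitary if each of its nonidentity elements has only
finitely many fixed points. We prove that no maximal cofinitary group on a countably
infinite set is closed in the symmetric group; equivalently, none is $G_\delta$. This
settles the remaining case of the problem of how simply such a group can be defined:
the $F_\sigma$ example of Mejak and Schrittesser has the least possible Borel
complexity. The main step shows that every maximal cofinitary group is oligomorphic,
and that so is each of its subgroups of index less than $\nonM$. A pointwise limit of
conjugates then gives a nonidentity element of the closure with infinitely many fixed
points. It also follows that a maximal cofinitary group satisfies no law and has finite
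centre. These results are proved in ZFC. Under the continuum hypothesis we construct a
maximal cofinitary group that is primitive but not doubly transitive.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a countably infinite set. A subgroup of $\Sym(\Omega)$ is
\emph{cofinitary} if each of its nonidentity elements fixes only finitely many points
\cite{Cameron1996}. It is a \emph{maximal cofinitary group} if, in addition, no
cofinitary group contains it properly. Zorn's lemma supplies such groups, and a series
of papers has asked how simple they can be as subsets of $\Sym(\Omega)$, with the
topology of pointwise convergence
\cite{GaoZhang,KastermansComplexity,HorowitzShelah,Schrittesser2023,MejakSchrittesser}.
The simplest known example, due to Mejak and Schrittesser \cite{MejakSchrittesser}, is
$F_\sigma$. That work left open whether a maximal cofinitary group can be closed, that
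is, whether it can be the full automorphism group of a structure on $\Omega$. We show
that it cannot.

\begin{theorem}\label{thm:main}
For every closed cofinitary group $G\le\Sym(\Omega)$ there is a permutation $f$ of
infinite order such that $\langle G,f\rangle$ is cofinitary and is the free product
$G*\langle f\rangle$. Thus no maximal cofinitary group is closed.
\end{theorem}

\begin{corollary}\label{cor:Gdelta}
No maximal cofinitary group is a $G_\delta$ subset of $\Sym(\Omega)$.
\end{corollary}

\begin{proof}
If a subgroup $G$ is $G_\delta$, then every coset of $G$ in its closure $\overline G$
is a dense $G_\delta$ subset of the Polish space $\overline G$. Any two such sets meet,
by the Baire category theorem. So $G=\overline G$, and Theorem~\ref{thm:main} applies.
\end{proof}

Together with \cite{MejakSchrittesser}, this determines the classes
$\boldsymbol\Sigma^0_\xi$, $\boldsymbol\Pi^0_\xi$, $\boldsymbol\Delta^0_\xi$ that
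contain a maximal cofinitary group: they are those that contain all $F_\sigma$ sets.

Behind Theorem~\ref{thm:main} is a statement about all maximal cofinitary groups,
definable or not. A subgroup of $\Sym(\Omega)$ is \emph{oligomorphic} if it has
finitely many orbits on $\Omega^n$ for every $n$. The cardinal $\nonM$ is the least
size of a nonmeagre set of reals, so $\aleph_1\le\nonM\le2^{\aleph_0}$.

\begin{theorem}\label{thm:oligo}
Let $G$ be a maximal cofinitary group and let $H\le G$ have index less than $\nonM$.
Then $H$ is oligomorphic and is not closed in $\Sym(\Omega)$. In particular, every
maximal cofinitary group is oligomorphic.
\end{theorem}

Two known theorems lie at the two ends of this statement. For $H=G$ it extends to
tuples of every length Kastermans's theorem that a maximal cofinitary group has finitely
many orbits on points \cite{KastermansTypes}. For $H=1$ it gives the bound
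$|G|\ge\nonM$ of Brendle, Spinas and Zhang \cite{BSZ}. It also restricts the abstract
group: $G$ is not soluble, does not have finite exponent, has finite centre, and has no
countably infinite direct factor (Corollary~\ref{cor:algebra}).

\subsection{Idea of the proof}

The limit step below parallels one in Sutherland's proof that the locally quaternion group is a $B$-group
\cite{Sutherland}. He works in a closed group in which certain infinite sets have very
small pointwise stabilizers \cite[Lemma~3.1]{Sutherland}. He forms words in a sequence
of conjugates, controls them through finitely many local types, and passes to a
pointwise limit. The limit belongs to the group and fixes an infinite set, but the
stabilizer of that set has no room for it \cite[\S4.3]{Sutherland}.

A cofinitary group has this rigidity in its extreme form, since every infinite set has
trivial pointwise stabilizer. What it may lack is finiteness of the local types. The new
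step here is to obtain that finiteness from maximality.

\begin{itemize}
\item \emph{Escape functions.} Suppose that each finite set $Z\subseteq\Omega$ can be
  assigned a point $\sigma(Z)$ so that every single $g\in G$ satisfies
  $\sigma(Z)\notin gZ$ for almost all $Z$. A back-and-forth construction guided by
  $\sigma$ then adjoins a free generator to $G$ and keeps the group cofinitary
  (Proposition~\ref{prop:escape}).
\item \emph{Right cosets.} Let $K\le G$ have countable index and infinitely many orbits.
  All elements of a right coset $Kg$ send a point $z$ into the same $K$-orbit. So one
  choice of $\sigma(Z)$ serves a whole coset, and a diagonalization over countably many
  cosets serves all of $G$ (Lemma~\ref{lem:countable}).
\item \emph{Finitely many local types.} The pointwise stabilizer of a finite set has
  countable index. If $G$ is maximal, each such stabilizer therefore has finitely many
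  orbits, and $G$ is oligomorphic.
\item \emph{The limit.} An oligomorphic group has nonidentity elements with arbitrarily
  many fixed points. With only finitely many types over each finite set, they can be
  conjugated so as to converge to a nonidentity permutation with infinitely many fixed
  points (Theorem~\ref{thm:limit}). A closed cofinitary group cannot contain it.
\end{itemize}

\subsection{Structure of the paper}

Section~\ref{s:setup} reduces the enlargement of a cofinitary group to finding an escape
function. Section~\ref{s:index} obtains escape functions from subgroups of small index,
and Section~\ref{s:limit} carries out the limit argument. Section~\ref{s:proof} proves
the two theorems and the algebraic corollary. Section~\ref{s:boundary}, the only one
that assumes more than ZFC, shows that under the continuum hypothesis ``oligomorphic''
cannot be improved to ``highly transitive'', even for primitive groups. The proof of
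Theorem~\ref{thm:main} uses no outside result. Theorem~\ref{thm:oligo} uses one, a
theorem of Bartoszy\'nski, and only when the index is uncountable.

\subsection{Historical remarks}

Adeleke \cite{Adeleke} and Truss \cite{Truss} showed that a countable cofinitary group
is never maximal; Cameron's survey \cite{Cameron1996} describes the early theory. The
method of adjoining a permutation one value at a time, so that each word eventually stops
gaining fixed points, goes back to this work and was developed in
\cite{Zhang,BSZ,KastermansComplexity,KastermansTypes}. Lemma~\ref{lem:arrow} and
Proposition~\ref{prop:escape} are a form of that method. Our use of Bartoszy\'nski's
theorem follows \cite{BSZ}.

Assuming $V=L$, Gao and Zhang \cite{GaoZhang} built a maximal cofinitary group with a
coanalytic generating set, and Kastermans \cite{KastermansComplexity} built one that is
itself coanalytic. Horowitz and Shelah \cite{HorowitzShelah} then found a Borel example
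with no extra axiom. Schrittesser \cite{Schrittesser2023} gave an arithmetical one, and
Mejak and Schrittesser \cite{MejakSchrittesser} gave a free $F_\sigma$ example with a
closed generating set. They noted that this complexity is optimal among free groups. For
maximal eventually different families of functions, the analogous objects without a
group structure, closed examples do exist \cite{Schrittesser2018}.

In the negative direction, Kastermans proved that a maximal cofinitary group is not
contained in a $\sigma$-compact set \cite{KastermansComplexity} and does not have
infinitely many orbits \cite{KastermansTypes}. The first result excludes the locally
compact closed groups. Cameron had conjectured that every closed cofinitary group is
locally compact, but Hjorth \cite{Hjorth} disproved this. To our knowledge, Kastermans's
two theorems were the strongest results towards Theorem~\ref{thm:main}.

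The conclusion of the limit step, Theorem~\ref{thm:limit}, is not new. It follows from
the Ryll-Nardzewski theorem and the compactness theorem; see \cite{Cameron1990} for this
background. We give a direct proof by limits of conjugates.

\subsection{Conventions}

Permutations are written to the left of their arguments, so $fg$ means ``first $g$, then
$f$''. For $G\le\Sym(\Omega)$ and $F\subseteq\Omega$, we denote by $G_{(F)}$ the subgroup
that fixes each point of $F$. A permutation lies in the closure $\overline G$ exactly
when each of its finite restrictions extends to an element of $G$. ``Countable'' includes
finite, and ``almost all'' means all but finitely many. The free group of rank $r$ is
$\Fr_r$.

\section{Setup and reduction}\label{s:setup}

We begin with the standard description of oligomorphic groups by their stabilizers.

\begin{lemma}[Stabilizer test]\label{lem:stab}
Let $G\le\Sym(\Omega)$.
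\begin{enumerate}
\item For every finite $F\subseteq\Omega$, the index of $G_{(F)}$ in $G$ is countable.
\item $G$ is oligomorphic if and only if $G_{(F)}$ has finitely many orbits on $\Omega$
  for every finite $F\subseteq\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar a\in\Omega^n$, where $n\ge0$, and let $F$ be the set of its entries. The index
of $G_{(F)}$ is the size of the orbit $G\bar a\subseteq\Omega^n$, which gives (1). The
$G$-orbits on $\Omega^{n+1}$ whose projection to the first $n$ coordinates is $G\bar a$
correspond bijectively to the $G_{(F)}$-orbits on $\Omega$, by
$G(\bar a,p)\leftrightarrow G_{(F)}p$. This gives the forward implication of (2) at once,
and the converse by induction on $n$.
\end{proof}

Let $f_1,\dots,f_r\in\Sym(\Omega)$. An \emph{arrow} of $f_j$ is a triple
$(j,p,f_j(p))$ with $p\in\Omega$, and its \emph{ends} are $p$ and $f_j(p)$. Applying
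$f_j$ to a point runs forwards along an arrow of $f_j$, and applying $f_j^{-1}$ runs
backwards along one.

\begin{lemma}[Last-arrow lemma]\label{lem:arrow}
Let $G$ be cofinitary and let $f_1,\dots,f_r\in\Sym(\Omega)$. List all their arrows
without repetition as $e_0,e_1,\dots$, name the ends of $e_n$ as $x_n,y_n$ in either
order, and put
\begin{equation}\label{eq:Zn}
Z_n=\{x_0,y_0,\dots,x_{n-1},y_{n-1},x_n\}.
\end{equation}
Suppose that
\begin{equation}\label{eq:fresh}
\text{for every }g\in G,\qquad y_n\notin gZ_n\ \text{ for almost all }n.
\end{equation}
Then the natural homomorphism $G*\Fr_r\to\langle G,f_1,\dots,f_r\rangle$ is an
isomorphism, and its image is cofinitary.
\end{lemma}

\begin{proof}
Both assertions follow if every nonidentity $w\in G*\Fr_r$ has finitely many fixed
points. The number of fixed points is unchanged by conjugation, and it is finite if $w$
is conjugate into $G$. Otherwise we pass to a cyclically reduced conjugate and assume
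\[
w=g_ks_k\cdots g_2s_2\,g_1s_1,\qquad k\ge1,
\]
where each $s_i$ is one of the formal letters $f_j^{\pm1}$, each $g_i$ lies in $G$, and,
with indices modulo $k$,
\begin{equation}\label{eq:reduced}
s_{i+1}=s_i^{-1}\quad\Longrightarrow\quad g_i\ne1 .
\end{equation}
By \eqref{eq:fresh} with $g=1$, almost every $y_n$ differs from all earlier $y_m$. A
nonidentity element of $G$ therefore fixes $y_n$ for only finitely many $n$. Choose $N$
such that, for all $n\ge N$ and all $i$,
\begin{enumerate}
\item[(a)] $y_n\notin Z_n\cup g_iZ_n\cup g_i^{-1}Z_n$;
\item[(b)] $g_i(y_n)\ne y_n$ if $g_i\ne1$.
\end{enumerate}

Let $p$ be fixed by $w$. Put $p_1=p$, $q_i=s_i(p_i)$ and $p_{i+1}=g_i(q_i)$, so that
$p_{k+1}=p_1$. Step $i$, from $p_i$ to $q_i$, runs along an arrow. Let $e_n$ be the last
arrow in the list that is used by any of the $k$ steps. Then all the points $p_i,q_i$ lie
in $Z_n\cup\{y_n\}$.

Suppose $n\ge N$. Some step begins or ends at $y_n$, so for some $i$ one of $q_i$ and
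$p_{i+1}$ equals $y_n$. Since $p_{i+1}=g_i(q_i)$, condition (a) prevents the other from
lying in $Z_n$. Hence
\[
q_i=p_{i+1}=y_n .
\]
By (a) again, $x_n\ne y_n$, and $y_n$ is not an end of any arrow before $e_n$. So step
$i$ arrives at $y_n$ along $e_n$, and step $i+1$ leaves along $e_n$ in the opposite
direction. Thus $s_{i+1}=s_i^{-1}$, and $g_i\ne1$ by \eqref{eq:reduced}. But $g_i$ fixes
$y_n$, contrary to (b).

Therefore $n<N$. In particular $p$ is an end of one of $e_0,\dots,e_{N-1}$, and $w$ has
at most $2N$ fixed points.
\end{proof}

The lemma does not require $G$ to be countable, because the exceptional values of $n$ in
\eqref{eq:fresh} may depend on $g$. The next definition isolates what is needed to
arrange \eqref{eq:fresh}.

\begin{definition}[Escape function]\label{def:escape}
An \emph{escape function} for $G\le\Sym(\Omega)$ is a map $\sigma$ from the nonempty
finite subsets of $\Omega$ to $\Omega$ such that, for every $g\in G$, only finitely many
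sets $Z$ satisfy $\sigma(Z)\in gZ$.
\end{definition}

\begin{proposition}[Free extension]\label{prop:escape}
If a cofinitary group $G$ has an escape function, then there is $f\in\Sym(\Omega)$ of
infinite order such that $\langle G,f\rangle=G*\langle f\rangle$ is cofinitary. In
particular $G$ is not maximal.
\end{proposition}

\begin{proof}
Let $\sigma$ be an escape function. The case $g=1$ of the definition shows that
$\sigma(Z)\in Z$ for only finitely many $Z$. After changing these finitely many values we
may assume that $\sigma(Z)\notin Z$ for all $Z$.

Enumerate $\Omega$, and build $f$ one arrow at a time. At step $n$ we have a finite
partial injection with arrows $e_0,\dots,e_{n-1}$. Let $x_n$ be the first point outside
its domain if $n$ is even, and the first point outside its range if $n$ is odd. Define
$Z_n$ by \eqref{eq:Zn}, put $y_n=\sigma(Z_n)$, and let $e_n$ be given by
\[
f(x_n)=y_n\quad(n\text{ even}),\qquad f(y_n)=x_n\quad(n\text{ odd}).
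\]
Since $y_n\notin Z_n$, the result is again a partial injection. By the choice of the
$x_n$, the union $f$ is a permutation. The sets $Z_n$ increase strictly, because
$y_n\in Z_{n+1}\setminus Z_n$. They are therefore pairwise distinct, and
Definition~\ref{def:escape} gives \eqref{eq:fresh}. Now apply Lemma~\ref{lem:arrow} with
$r=1$.
\end{proof}

\section{Subgroups of small index}\label{s:index}

Throughout this section $K\le G\le\Sym(\Omega)$, and $K$ has infinitely many orbits on
$\Omega$. For $g\in G$ and $z\in\Omega$, the set $Kgz$ is the $K$-orbit of $g(z)$. It
depends on $g$ only through the right coset $Kg$.

\begin{lemma}[Countable index]\label{lem:countable}
If $K$ has countable index in $G$, then $G$ has an escape function.
\end{lemma}

\begin{proof}
Write $G=\bigcup_{i\ge0}Kg_i$, and list the nonempty finite subsets of $\Omega$ without
repetition as $Y_0,Y_1,\dots$. The set
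\[
\bigcup_{i\le m}\ \bigcup_{z\in Y_m}Kg_iz
\]
is a union of finitely many $K$-orbits, so we can choose $\sigma(Y_m)$ outside it. If
$g\in Kg_i$, then this set contains $gY_m$ for every $m\ge i$. Hence
$\sigma(Y_m)\notin gY_m$ for every $m\ge i$.
\end{proof}

\begin{remark}
The side of the cosets matters, since $K$ need not be normal. A left coset $gK$ sends $z$
into $gKz$, which is an orbit of $gKg^{-1}$. The hypothesis on $K$ gives no reason why
finitely many orbits of different conjugates should fail to cover $\Omega$.
\end{remark}

Lemma~\ref{lem:countable} is all that Theorem~\ref{thm:main} needs from this section. For
larger indices the diagonalization is supplied by the following characterization of
$\nonM$.

\begin{theorem}[Bartoszy\'nski \cite{Bartoszynski}; see also {\cite[Section~2.4]{BJ}}]
\label{thm:bart}
The cardinal $\nonM$ is the least size of a family $\Phi\subseteq\N^\N$ such that every
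$\psi\in\N^\N$ agrees with some member of $\Phi$ at infinitely many arguments.
\end{theorem}

\begin{lemma}[Index less than $\nonM$]\label{lem:nonM}
If $K$ has index less than $\nonM$ in $G$, then $G$ has an escape function.
\end{lemma}

For a given $Z$, each coset forbids at most $|Z|$ orbits. We use the usual device of
coding an orbit by a tuple of length $|Z|$, with one coordinate for each orbit to be
avoided.

\begin{proof}
Let $\mathcal O$ be the countably infinite set of $K$-orbits on $\Omega$. For each
nonempty finite $Z\subseteq\Omega$ fix a bijection $\beta_Z:\mathcal O\to\N^Z$. Let $D$ be
the countably infinite set of pairs $(Z,z)$ with $Z\subseteq\Omega$ finite and $z\in Z$.
For each right coset $Kg$ define $\varphi_{Kg}:D\to\N$ by
\[
\varphi_{Kg}(Z,z)=\beta_Z(Kgz)(z).
\]
There are fewer than $\nonM$ of these functions. By Theorem~\ref{thm:bart}, some
$\psi:D\to\N$ agrees with each of them at only finitely many arguments. Let $O_Z$ be the
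orbit with $\beta_Z(O_Z)(z)=\psi(Z,z)$ for all $z\in Z$, and choose $\sigma(Z)\in O_Z$.

Suppose that $\sigma(Z)=g(z)$ with $g\in G$ and $z\in Z$. Then $O_Z=Kgz$, and so
$\psi(Z,z)=\varphi_{Kg}(Z,z)$. For fixed $g$ this holds for only finitely many pairs
$(Z,z)$. Hence $\sigma$ is an escape function.
\end{proof}

\section{Pointwise limits of conjugates}\label{s:limit}

Throughout this section $G\le\Sym(\Omega)$ is oligomorphic. We construct an element of
$\overline G$ through its finite restrictions, keeping at each stage the possibility of
further fixed points.

\begin{definition}[Rich maps]\label{def:rich}
A finite partial injection $\pi$ of $\Omega$ is \emph{rich} if, for every $k$, some
element of $G$ extends $\pi$ and has at least $k$ fixed points.
\end{definition}

It is enough to check this for infinitely many $k$. The inverse of a rich map is rich.

\begin{lemma}[Extension of rich maps]\label{lem:rich}
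\leavevmode
\begin{enumerate}
\item There are distinct points $a,b$ such that $\{(a,b)\}$ is rich.
\item If $\pi$ is rich and $p\in\Omega$, then $\pi$ has a rich extension whose domain and
  range both contain $p$.
\item If $\pi$ is rich, then $\pi\cup\{(p,p)\}$ is rich for some $p\notin\dom\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{lem:stab}(2), the pointwise stabilizer of a set of $k$ points has
finitely many orbits on the infinite set $\Omega$, so it is nontrivial. Choose
$g_k\in G$ with at least $k$ fixed points and a point $a_k$ with
$b_k=g_k(a_k)\ne a_k$. Infinitely many of the pairs $(a_k,b_k)$ lie in the $G$-orbit of a
single pair $(a,b)$, and $a\ne b$. For these $k$ choose $u_k\in G$ with $u_k(a)=a_k$ and
$u_k(b)=b_k$. Then $u_k^{-1}g_ku_k$ sends $a$ to $b$ and has at least $k$ fixed points.

For the other two parts, choose $g_k\in G$ extending $\pi$ with at least $k$ fixed
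points. If a finite set $F$ contains $\dom\pi\cup\ran\pi$ and $u\in G_{(F)}$, then
$u^{-1}g_ku$ also extends $\pi$ and has at least $k$ fixed points. Moreover $G_{(F)}$ has
finitely many orbits on $\Omega$.

(2) Take $F=\dom\pi\cup\ran\pi\cup\{p\}$. There is a point $q$ such that, for infinitely
many $k$, we have $g_k(p)=u_k(q)$ with $u_k\in G_{(F)}$. As $u_k$ fixes $p$, the
conjugate $u_k^{-1}g_ku_k$ sends $p$ to $q$. So $\pi\cup\{(p,q)\}$ is rich. The same
argument, applied to the inverse of this map, puts $p$ into the range.

(3) Take $F=\dom\pi\cup\ran\pi$. For $k>|F|$ the element $g_k$ fixes a point
$p_k\notin F$. There is a point $p$ such that, for infinitely many $k$, we have
$p_k=u_k(p)$ with $u_k\in G_{(F)}$. Then $p\notin F$, and $u_k^{-1}g_ku_k$ fixes $p$. So
$\pi\cup\{(p,p)\}$ is rich.
\end{proof}

\begin{theorem}[A limit with infinite fixed set]\label{thm:limit}
The closure of an oligomorphic group contains a nonidentity permutation with infinitely
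many fixed points. Hence no closed cofinitary group is oligomorphic.
\end{theorem}

\begin{proof}
Enumerate $\Omega$ as $z_0,z_1,\dots$, and let $\pi_0=\{(a,b)\}$ be as in
Lemma~\ref{lem:rich}(1). Given a rich map $\pi_n$, parts (2) and (3) of that lemma give a
rich extension $\pi_{n+1}$ that has $z_n$ in its domain and range and has more fixed
points than $\pi_n$. The union $g=\bigcup_n\pi_n$ is a permutation of $\Omega$. It moves
$a$ and fixes infinitely many points. Every finite restriction of $g$ is contained in
some $\pi_n$ and so extends to an element of $G$. Thus $g\in\overline G$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:oligo}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be closed and cofinitary. By Theorem~\ref{thm:limit} it is not oligomorphic. By
Lemma~\ref{lem:stab}, there is a finite set $F$ such that $K=G_{(F)}$ has infinitely many
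orbits on $\Omega$, and $K$ has countable index in $G$. Lemma~\ref{lem:countable} gives
an escape function for $G$, and Proposition~\ref{prop:escape} gives the required
permutation $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oligo}]
Suppose that $H$ is not oligomorphic. By Lemma~\ref{lem:stab}, some $K=H_{(F)}$ with $F$
finite has infinitely many orbits on $\Omega$, and
\[
|G:K|\le|G:H|\cdot\aleph_0<\nonM,
\]
because $\nonM$ is uncountable. By Lemma~\ref{lem:nonM} and
Proposition~\ref{prop:escape}, $G$ is not maximal, a contradiction. So $H$ is
oligomorphic. It is also cofinitary, so it is not closed, by Theorem~\ref{thm:limit}.
\end{proof}

General properties of oligomorphic groups now pass to maximal cofinitary groups. The two
below are known for oligomorphic groups; the first also follows from Macpherson's theorem
that closed oligomorphic groups contain nonabelian free subgroups \cite{Macpherson}. We
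include the short proofs.

\begin{corollary}[Laws and centralizers]\label{cor:algebra}
Let $G$ be a maximal cofinitary group and let $H\le G$ have index less than $\nonM$.
\begin{enumerate}
\item $H$ satisfies no nontrivial group law. In particular $G$ is not soluble and does
  not have finite exponent.
\item The centralizer of $H$ in $\Sym(\Omega)$ is finite. In particular $G$ has finite
  centre and no countably infinite direct factor.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:oligo}, $H$ is oligomorphic.

(1) Let $w\ne1$ be a reduced word in the free generators $t_1,\dots,t_r$ of $\Fr_r$, and
let $B\subseteq\Fr_r$ be the set of its final segments, including $1$ and $w$. Fix a
left-invariant linear order on $\Fr_r$ and an order of type $\omega$ on $\Omega$. By
Ramsey's theorem there is an infinite $X\subseteq\Omega$ such that, for each $m\le|B|$,
all increasing $m$-tuples from $X$ lie in one $H$-orbit. Choose a strictly increasing map
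$b\mapsto a_b$ from $B$ to $X$. Left multiplication by $t_j$ is increasing, so there is
$h_j\in H$ with $h_j(a_b)=a_{t_jb}$ whenever $b$ and $t_jb$ both lie in $B$. Reading $w$
from the right, we see that $w(h_1,\dots,h_r)$ sends $a_1$ to $a_w\ne a_1$.

(2) Let $p_1,\dots,p_m$ represent the $H$-orbits on $\Omega$. A permutation $c$ that
centralizes $H$ is determined by the points $c(p_i)$, and $c(p_i)$ is fixed by the
stabilizer of $p_i$ in $H$. That stabilizer has finitely many orbits, and hence finitely
many fixed points. So there are finitely many such $c$. Finally, if $G=H\times L$ with
$L$ countable, then $H$ has countable index and is centralized by $L$, so $L$ is finite.
\end{proof}

\section{The boundary of the theorem}\label{s:boundary}

The example of \cite{MejakSchrittesser} shows that ``closed'' in Theorem~\ref{thm:main}
cannot be weakened to ``$F_\sigma$'' or to ``generated by a closed set''. For
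Theorem~\ref{thm:oligo}, one might expect more than finitely many orbits on tuples.
Intransitive maximal cofinitary groups exist under Martin's axiom
\cite{KastermansTypes}, so the natural guess is that every primitive one is highly
transitive. This fails under the continuum hypothesis.

\begin{proposition}[An order-preserving example]\label{prop:order}
Assume the continuum hypothesis. There is a maximal cofinitary subgroup of $\Sym(\Q)$
that is primitive and preserves the order of $\Q$. In particular it is not doubly
transitive.
\end{proposition}

The transfinite induction is the usual one, but its single step has to change. A
permutation $f$ is normally excluded by adjoining an element that agrees with $f$
infinitely often, and no increasing map does so when $f$ is decreasing. We instead adjoin
two elements $u,v$ for which $vf$ and $fu$ agree infinitely often.

\begin{lemma}[Excluding one permutation]\label{lem:exclude}
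Let $G\le\Aut(\Q,<)$ be countable and cofinitary, and let $f\in\Sym(\Q)\setminus G$.
There is a countable cofinitary group $G'$ with $G\le G'\le\Aut(\Q,<)$ such that
$\langle G',f\rangle$ is not cofinitary.
\end{lemma}

\begin{proof}
If $f$ agrees with an element of $G$ at infinitely many points, take $G'=G$. Assume that
it does not, and write $G=\{g_0,g_1,\dots\}$. Passing twice to a monotone subsequence,
choose rationals $a_0,a_1,\dots$ such that both $(a_k)$ and $(b_k)=(f(a_k))$ are strictly
monotone. Let $\alpha,\beta\in\R\cup\{\pm\infty\}$ be their limits.

\emph{Admissible maps.} Call a finite partial map $\pi$ of $\Q$
\emph{$\alpha$-admissible} if $\pi\cup\{(\alpha,\alpha)\}$ is a strictly increasing map,
and $(\alpha,\alpha)\in\pi$ in case $\alpha\in\Q$. Such a map can be extended in two ways.
\begin{enumerate}
\item[(a)] If $x\in\Q\setminus\dom\pi$, then $\pi\cup\{(x,y)\}$ is $\alpha$-admissible
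  for all rationals $y$ in some nonempty open interval. The same holds with domain and
  range exchanged.
\item[(b)] If $k$ and $l$ are both large, then $a_k\notin\dom\pi$ and
  $\pi\cup\{(a_k,a_l)\}$ is $\alpha$-admissible. Indeed, $a_k$ and $a_l$ lie on the same
  side of $\alpha$, and they separate $\alpha$ from all points of $\dom\pi\cup\ran\pi$ on
  that side.
\end{enumerate}
The same definition and statements apply to $\beta$ and $(b_k)$.

\emph{The construction.} We build $u$ as a union of $\alpha$-admissible maps and $v$ as a
union of $\beta$-admissible maps, listing their arrows in the order in which they are
added. Begin with $u(\alpha)=\alpha$ if $\alpha\in\Q$, and with $v(\beta)=\beta$ if
$\beta\in\Q$. Choose a rational $c\ne\alpha$ with $f(c)\ne\beta$. By (a), we can define
$u(c)$ and then $v(f(c))$ so that
\begin{equation}\label{eq:differ}
v(f(c))\ne f(u(c)).
\end{equation}
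The ends of these initial arrows are named arbitrarily. Every later arrow $e_n$ will
satisfy, in the notation \eqref{eq:Zn},
\begin{equation}\label{eq:choice}
y_n\notin g_0Z_n\cup\dots\cup g_nZ_n .
\end{equation}

Enumerate $\Q$ and proceed in rounds of six arrows. The first four put the first missing
rational into $\dom u$, $\ran u$, $\dom v$ and $\ran v$, respectively. In each case that
rational is $x_n$, and (a) offers infinitely many choices of the other end $y_n$, so
\eqref{eq:choice} can be met. The last two arrows of the round are
\[
e_n:\ u(a_k)=a_l,\qquad e_{n+1}:\ v(b_k)=b_l,
\]
with $(x_n,y_n)=(a_k,a_l)$ and $(x_{n+1},y_{n+1})=(b_k,b_l)$. Fix $k$ large enough for
(b) to apply to both maps. This determines $Z_n$, and $Z_{n+1}=Z_n\cup\{a_l,b_k\}$.
Condition \eqref{eq:choice} for $n$ and $n+1$ asks that $a_l$ and $b_l$ avoid finite sets
that do not depend on $l$, and that $f(a_l)\ne g_i(a_l)$ for $i\le n+1$. By our
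assumption on $f$, these conditions and (b) hold for almost all $l$. Choose such an $l$.

\emph{Conclusion.} The resulting maps $u,v$ lie in $\Aut(\Q,<)$. Condition
\eqref{eq:choice} implies \eqref{eq:fresh}, so $G'=\langle G,u,v\rangle$ is cofinitary by
Lemma~\ref{lem:arrow}. Each round gives a new point $a_k$ with
$v(f(a_k))=b_l=f(u(a_k))$. Thus $(fu)^{-1}vf\in\langle G',f\rangle$ has infinitely many
fixed points, and it is not the identity by \eqref{eq:differ}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
Let $G_0$ be the group of maps $x\mapsto ax+b$ with $a,b\in\Q$ and $a>0$. It is countable
and cofinitary. It is transitive on two-element subsets of $\Q$, and hence primitive.

List $\Sym(\Q)$ as $(f_\xi)_{\xi<\omega_1}$, and define an increasing chain of countable
cofinitary groups $G_\xi\le\Aut(\Q,<)$ as follows. Take unions at limit ordinals. If
$f_\xi\in G_\xi$, put $G_{\xi+1}=G_\xi$. Otherwise let $G_{\xi+1}$ be the group that
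Lemma~\ref{lem:exclude} gives for $G_\xi$ and $f_\xi$.

The union $G$ of the chain is cofinitary, primitive and order-preserving. If
$f_\xi\notin G$, then $\langle G,f_\xi\rangle$ contains
$\langle G_{\xi+1},f_\xi\rangle$, which is not cofinitary. So $G$ is maximal.
\end{proof}

Two questions remain. One is whether Proposition~\ref{prop:order} holds in ZFC. The other
is whether a maximal cofinitary group can carry a Polish group topology finer than that
of pointwise convergence.

\end{document}
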